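\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb R}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\M{\mathrm M}
\def\T{\mathsf T}
\def\G{\mathsf G}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\l{\langle}
\def\r{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator*{\Mean}{Mean}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Double recurrence near $L^1\times L^2$]{Double recurrence and the bilinear maximal function near $L^1\times L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bourgain's double recurrence averages
$$
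\frac1N\sum_{n=1}^N f(\tau^{\beta_1n}x)\,g(\tau^{\beta_2n}x)
$$
converge almost everywhere for $g\in L^2$ and $f\in L(\log\log L)^\kappa$, $\kappa>8$. This follows from a sparse bound for the bilinear maximal function, which also holds for the maximally truncated bilinear Hilbert transform. The weak-type norms of both operators on $L^p\times L^2$ are $O((\log p')^8)$ as $p\to1$. For the second operator this is optimal up to the value of the exponent. The proof combines a multi-frequency Calder\'on-Zygmund decomposition with the additive structure of the large spectrum of $f$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\tau$ be an invertible measure preserving transformation of a probability space $(X,\mu)$, and let $\beta_1,\beta_2$ be distinct nonzero integers. The \emph{double recurrence averages}
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^N f(\tau^{\beta_1n}x)\,g(\tau^{\beta_2n}x)
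\end{equation}
converge almost everywhere for bounded $f,g$, by a theorem of Bourgain \cite{B90}. For unbounded functions, convergence is governed by the first of the two operators
\begin{align*}
\mathcal M(f,g)(x)&=\sup_{R>0}\frac1{2R}\int_{-R}^R|f(x+\beta_1t)g(x+\beta_2t)|\,\d t,\\
\mathcal H^*(f,g)(x)&=\sup_{0<\eps<R}\Big|\int_{\eps<|t|<R}f(x+\beta_1t)g(x+\beta_2t)\,\frac{\d t}t\Big|,
\end{align*}
in which $\beta_1,\beta_2$ may be any distinct nonzero reals. The second is the maximal truncation of the bilinear Hilbert transform $\mathcal H$ of \cite{LT}. Lacey \cite{L} bounded both on $L^p\times L^r$ for $p,r>1$ and $0<\frac1p+\frac1r<\frac32$; see also \cite{DTT}. For $\mathcal H$, the restriction $\frac1p+\frac1r<\frac32$ is removed in the recent preprint \cite{Full}. The averages \eqref{avg} converge on $L^1\times L^\infty$, by the maximal ergodic theorem, and may diverge on $L^1\times L^1$ \cite{AB}.

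The subject of this article is the integrability of $f$ needed when $g\in L^2$. The published upper bounds at the corner $L^1\times L^2$ that we know of concern the untruncated operator $\mathcal H$, and they lose a logarithm \cite{BG,DPT}. In particular, the weak-type norm of $\mathcal H$ on $L^p\times L^2$ is $O(p')$ as $p\to1$ \cite{DF}. Whether any of these estimates is sharp is left open in \cite[Section 2]{DP}. Some loss is necessary \cite{AG}, and \cite{UQ} gives a lower bound by the square root of a \emph{double} logarithm.

We show that the loss is doubly logarithmic, even for the maximal operators. Roughly speaking, if $f$ has size $H$ relative to its averages, then $\mathcal M(f,\cdot)$ and $\mathcal H^*(f,\cdot)$ act on $L^2$ with norm $(\log\log H)^8$ outside an exceptional set. The precise statements, and the resulting ergodic theorem, are in Section \ref{secmain}. We do not determine the best exponent in place of $8$, nor whether \eqref{avg} converges on $L^1\times L^2$ itself.

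The usual treatment of maximal truncations \cite{B89,L,DTT} loses the logarithm of the number of relevant frequencies, which here would be $\log H$. We avoid this loss by using the additive structure of these frequencies. The multi-frequency Calder\'on-Zygmund decomposition is due to Nazarov, Oberlin and Thiele \cite{NOT}, and the idea of performing it at frequencies selected from $f$ itself is due to Di Plinio and Ou \cite{DPO}. Our selection is a multi-scale form of Chang's lemma \cite{C}. A related use of Zygmund's inequality, for lacunary frequencies, appears in \cite{DL}.

\subsection*{Notation}
Implicit constants may depend on $\beta_1,\beta_2$ and on fixed bump functions. The interval $I$ has center $c(I)$, its concentric dilates are $aI$, and
\[
\chi_I(x)=\Big(1+\frac{|x-c(I)|^2}{|I|^2}\Big)^{-\frac12},\qquad [f]_I=\frac1{|I|}\int|f|\chi_I^{10}.
\]
Young functions $\Phi$ are normalized by $\Phi(1)=1$. We write $\l f\r_{p,I}$ and $\l f\r_{\Phi,I}$ for the $L^p$ and Luxemburg averages over $I$, and $\M_p,\M_\Phi$ for the corresponding maximal operators, with $\M=\M_1$. Finally, $\Phi_\kappa$ is a Young function comparable to $t(\log\log(\e^\e+t))^\kappa$.

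\section{Main results}\label{secmain}

\subsection{Estimates near the corner}
The ergodic theorem reads as follows.

\begin{theorem}\label{thmerg}
Let $\kappa>8$. If $\int_X\Phi_\kappa(|f|)\,\d\mu<\infty$ and $g\in L^2(X)$, then the averages \eqref{avg} converge almost everywhere.
\end{theorem}

In the next two theorems, $\mathcal T$ is either $\mathcal M$ or $\mathcal H^*$.

\begin{theorem}\label{thmweak}
For $1<p\le\frac32$, $2\le r\le\infty$ and $\frac1s=\frac1p+\frac1r$,
\begin{equation}\label{weak}
\|\mathcal T(f,g)\|_{s,\infty}\lesssim(\log p')^8\|f\|_p\|g\|_r.
\end{equation}
Furthermore, for $\kappa>8$,
\begin{equation}\label{modular}
|\{\mathcal T(f,g)>1\}|\lesssim_\kappa\int\Phi_\kappa(|f|)+\int_{|g|>1}|g|^2 .
\end{equation}
\end{theorem}

\begin{remark}
The constant in \eqref{weak} is $\gtrsim(\log p')^{1/2}$ for $\mathcal H$, and hence for $\mathcal H^*$. Indeed, by \cite[Proposition 23.1]{UQ}, for small $\lambda$ there are $A,B\subset[0,1]$ of positive measure such that $F=\{|\mathcal H(\one_A,\one_B)|>\lambda\}$ satisfies
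\[
\lambda|F|^{1+\frac1r}\gtrsim|A||B|^{\frac1r}\sqrt{\log\log(1/\lambda)}.
\]
The $L^2\times L^\infty$ bound gives $|F|\lesssim\lambda^{-2}|A|$, and the claim follows by taking $p'=\log(1/\lambda)$. This remark is not used below.
\end{remark}

Both theorems follow from an estimate of the type introduced in \cite{CDPO}.

\begin{theorem}\label{thmsparse}
Let $\Phi$ be a Young function, $H_n=\exp\exp2^n$, and
\[
C_\Phi=1+\sum_{n\ge0}2^{8n}\frac{H_n}{\Phi(H_n)}.
\]
Then
\[
\int\mathcal T(f,g)|h|\lesssim C_\Phi\int\sup_{I\ni x}\,\l f\r_{\Phi,I}\l g\r_{2,I}\l h\r_{2,I}\,\d x .
\]
\end{theorem}

By monotone convergence for $\mathcal M$, and then Fatou's lemma for $\mathcal H^*$, it suffices to treat bounded, compactly supported functions on $\R$.

\subsection{Model sums}
Let $\gamma=(1,-\beta_1/\beta_2,1-\beta_1/\beta_2)$, whose entries are nonzero. A \emph{tile} $s$ consists of a dyadic interval $I_s$, a frequency $\xi_s$, and intervals $\omega_{s,1},\omega_{s,2},\omega_{s,3}$. Each $\omega_{s,k}$ has length comparable to $|I_s|^{-1}$ and lies within $O(|I_s|^{-1})$ of $\gamma_k\xi_s$. Tiles with the same interval $I$ have $c|I|^{-1}$-separated frequencies, and
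\begin{equation}\label{rankone}
\text{for each $\xi\in\R$, $\ \gamma_k\xi\in2\omega_{s,k}$ holds for at most one $k$.}
\end{equation}
\emph{Wave packets} are functions $\varphi_{s,k}$ with spectrum in $\omega_{s,k}$ such that
\[
\big|\partial^j(\e^{-i\gamma_k\xi_sx}\varphi_{s,k})\big|\le C_{j,n}|I_s|^{-1-j}\chi_{I_s}^n\qquad\forall j,n\ge0.
\]
For a finite collection $S$ we write $a_s=\l f,\varphi_{s,1}\r$, $b_s=\l g,\varphi_{s,2}\r$, and
\begin{gather*}
T_Sg=\sum_{s\in S}|I_s|a_sb_s\varphi_{s,3},\qquad T^*_Sg=\sup_{\ell>0}\big|T_{\{s\in S:|I_s|\ge\ell\}}g\big|,\\
\Lambda_S(f,g,h)=\sum_{s\in S}|I_s||a_sb_s\l h,\varphi_{s,3}\r|,\qquad\Lambda_S^*(f,g,h)=\int T_S^*g\,|h|.
\end{gather*}

It suffices to prove Theorem \ref{thmsparse} for the forms $\Lambda^*_S$. We recall this standard reduction \cite{L,DTT}. For a Schwartz function $\psi$, put
\[
B_j^\psi=\int f(\cdot+\beta_1t)g(\cdot+\beta_2t)2^{-j}\psi(2^{-j}t)\,\d t.
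\]
Suppose first that $\widehat\psi$ is supported in a fixed annulus. Cut the symbol of $B_j^\psi$ smoothly into squares of side $c2^{-j}$, where a small $c$ ensures \eqref{rankone}. Expand each piece in a Fourier series and apply the sampling theorem to the output. This dominates $\sup_{j_1\le j_2}|\sum_{j_1\le j\le j_2}B_j^\psi|$ by a rapidly convergent sum of limits of operators $T_S^*g$.

Now let $\phi_0$ be a band-limited Schwartz function with $\widehat{\phi_0}=1$ near $0$. Then $B_j^{\phi_0}$ is a telescoping sum of the above type. Any band-limited Schwartz function is a multiple of $\phi_0$ plus a sum of dilates of annular functions with geometrically decaying coefficients. Choosing one that majorizes $\one_{[-1,1]}$ covers $\mathcal M$. The kernel $\phi_0*\mathrm{p.v.}\frac1t$ is also a sum of the above type, and it differs from $t^{-1}\one_{|t|>1}$ by a bounded, rapidly decaying function. This covers $\mathcal H^*$.

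We say that $g,h$ are \emph{normalized} on $S$ if $\inf_{I_s}\M_2g\le1$ and $\inf_{I_s}\M_2h\le1$ for all $s\in S$. The core of the article is the following local estimate.

\begin{proposition}\label{local}
Let $I_s\subset J_0$ for all $s\in S$, and let $g,h$ be normalized on $S$. Suppose that $|f|\le H$, where $H\ge100$, and that
\begin{equation}\label{favg}
\inf_{I_s}\M f\le1\qquad\forall s\in S.
\end{equation}
Then $\Lambda_S^*(f,g,h)\lesssim(\log\log H)^8|J_0|$.
\end{proposition}

\begin{remark}
Locally, the frequencies at which $f$ is large lie near the signed sums of $K=(\log H)^{O(1)}$ generators. There may be exponentially many such sums, but their differences occupy only $K^{O(1)}$ dyadic scales. Between consecutive scales of this kind the sums are well separated, and their additive structure gives a maximal inequality with no dependence on their number. The $K^{O(1)}$ ranges of scales are then combined at the cost of a power of $\log K$.
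\end{remark}

\subsection{Plan of the article}
Section \ref{secded} derives the three theorems from Proposition \ref{local}. Sections \ref{secelem} and \ref{secspan} contain preliminary estimates for model sums and for spans of few frequencies. Proposition \ref{local} is proved in Section \ref{secproof}, up to two lemmata whose proofs occupy Sections \ref{secL2} and \ref{secsel}.

\section{From the local estimate to the main theorems}\label{secded}

\begin{remark}[Localization]\label{remloc}
Suppose $I_s\subset3J$ for all $s\in S$. For even $n$, the function $\chi_J^{-n}$ is a polynomial, so $\chi_J^{-n}\varphi_{s,k}$ is again a wave packet. Hence, in an estimate valid for all wave packets, we may replace any of $f,g,h$ by its product with $\chi_J^n$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmsparse}]
First, Proposition \ref{local} holds with bound $C_\Phi|J_0|$ if the assumptions on $f$ are replaced by $\inf_{I_s}\M(\Phi(|f|))\lesssim1$. To see this, put $\delta_n=H_n/\Phi(H_n)+H_n^{-1}$. Since $t/\Phi(t)$ is nonincreasing, the proposition applies to a constant multiple of $\delta_n^{-1}f\one_{H_n<|f|\le H_{n+1}}$ with $H=H_{n+1}^2$. This piece of $f$ contributes $O(2^{8n}\delta_n|J_0|)$, and $f\one_{|f|\le H_0}$ contributes $O(|J_0|)$.

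For a dyadic interval $J$ let $f_J=f\chi_J^{10}$, and similarly for $g,h$. Define $\alpha_k=\alpha_k(J)$ by
\[
\int\Phi(|f_J|/\alpha_1)=\int|g_J/\alpha_2|^2=\int|h_J/\alpha_3|^2=|J|.
\]
Let $E_J$ be the set where the maximal function of one of these three integrands exceeds a large constant, so that $|E_J|\le|J|/2$. By Remark \ref{remloc}, the tiles with $I_s\subset J$ and $I_s\not\subset E_J$ contribute $O(C_\Phi|J|\alpha_1\alpha_2\alpha_3)$. Start from the maximal intervals $I_s$ and iterate on the maximal dyadic intervals in $J\cap E_J$. The resulting sets $J\setminus E_J$ are pairwise disjoint.

By convexity, $\alpha_1\lesssim\sum_{n\ge0}2^{-9n}\l f\r_{\Phi,2^nJ}$, and likewise for $\alpha_2,\alpha_3$. An average over an interval is at most $2^n$ times the average over its $2^n$-fold dilate. Therefore
\[
\alpha_1\alpha_2\alpha_3\lesssim\sup_{n\ge0}\,\l f\r_{\Phi,2^nJ}\l g\r_{2,2^nJ}\l h\r_{2,2^nJ}.
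\]
Integrating over $J\setminus E_J$ and summing over $J$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmweak}]
We have $C_\Phi\lesssim(\log p')^8$ for $\Phi(t)=t^p$, and $C_{\Phi_\kappa}<\infty$ for $\kappa>8$.

For \eqref{weak}, let $F\subset\{\mathcal T(f,g)>\lambda\}$ have finite positive measure. By scaling we may assume $|F|=\|f\|_p=\|g\|_r=1$. For a large absolute $C$, the set $\Omega=\{\M_pf>C\}\cup\{\M_2g>C\}$ has measure at most $\frac12$. Let $h=\one_{F\setminus\Omega}$. Only intervals meeting $\R\setminus\Omega$ contribute in Theorem \ref{thmsparse}, whence
\[
\lambda\lesssim(\log p')^8\|\min(\M_pf,C)\|_{9/5}\|\M_2h\|_{9/4}\lesssim(\log p')^8.
\]

For \eqref{modular}, take $\lambda=1$, do not rescale, and let $\Omega=\{\M_{\Phi_\kappa}f>1\}\cup\{\M_2g>2\}$. The measure of $\Omega$ is bounded by the right side of \eqref{modular}. For $t\le1$,
\[
|\{\M_{\Phi_\kappa}f>t\}|\lesssim\int\Phi_\kappa(|f|/t)\lesssim t^{-3/2}\int\Phi_\kappa(|f|).
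\]
If $|F|>2|\Omega|$, the same argument gives $|F|\lesssim(\int\Phi_\kappa(|f|))^{5/9}|F|^{4/9}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmerg}]
Applying \eqref{modular} to step functions gives the same inequality for the discrete bilinear maximal function on $\mathbb Z$. Apply it to long segments of orbits and integrate over $X$, as in Calder\'on's transference principle. After replacing $(f,g)$ by $(Rf/\eps,g/R)$, we find that the maximal function $\mathcal M_\tau$ of \eqref{avg} satisfies
\[
\mu\{\mathcal M_\tau(f,g)>\eps\}\lesssim\int\Phi_\kappa(R|f|/\eps)\,\d\mu+R^{-2}\|g\|_2^2\qquad\forall\eps,R>0 .
\]
Thus $\mathcal M_\tau(f\one_{|f|>n},g)\to0$ in measure as $n\to\infty$. The averages of the pair $(f\one_{|f|\le n},g)$ converge almost everywhere, by \cite{B90} and the maximal ergodic theorem. The result follows.
\end{proof}

\section{Elementary estimates for model sums}\label{secelem}

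\subsection{Trees and sizes}
A \emph{tree} $\T$ is a collection of tiles with top data $(I_\T,\xi_\T)$. Here $I_\T$ is the interval of one of its tiles, and $I_s\subset I_\T$, $|\xi_s-\xi_\T|\le C_0|I_s|^{-1}$ for all $s\in\T$, with $C_0$ a large constant. The tree is \emph{$k$-lacunary} if $\gamma_k\xi_\T\notin2\omega_{s,k}$ for all $s\in\T$. Any subset of a tree is a union of trees with disjoint top intervals. By \eqref{rankone}, every tree splits into three subsets, each lacunary for two values of $k$. Let
\[
\size_k(u;S)=\sup\Big(\frac1{|I_\T|}\sum_{s\in\T}|I_s||\l u,\varphi_{s,k}\r|^2\Big)^{\frac12},
\]
the supremum being over $k$-lacunary trees $\T\subset S$, which include all singletons. After the usual splitting of the tiles into $O(1)$ sparser families, the following facts hold; see \cite{MTT,Th}.
\begin{itemize}
\item[(S1)] $\size_k(u;S)\lesssim\sup_{s\in S}[u]_{I_s}$.
\item[(S2)] If $\size_k(u;S)\le\sigma$, one can remove from $S$ disjoint trees with $\sum|I_\T|\lesssim\sigma^{-2}\|u\|_2^2$ so that the remainder has $\size_k\le\sigma/2$.
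\item[(S3)] For a tree $\T$, $\ \Lambda_\T(u_1,u_2,u_3)\lesssim|I_\T|\prod_k\size_k(u_k;\T)$.
\end{itemize}
We denote by $\|S\|_f$ the best constant in $\Lambda_S(f,u,v)\le\|S\|_f\|u\|_2\|v\|_2$. By averaging over signs, disjoint subsets $S_j\subset S$ satisfy
\begin{equation}\label{signs}
\sum_j\|T_{S_j}g\|_2^2\le\|S\|_f^2\|g\|_2^2.
\end{equation}

\begin{lemma}\label{basic}
If $\size_1(f;S)\le\sigma$ and $\|f\|_\infty\le N\sigma$ with $N\ge10$, then $\|S\|_f\lesssim\sigma(\log N)^4$.
\end{lemma}

\begin{proof}
Let $\sigma=1$ and $\eps=1/\log N$. Suppose first that $|u|\le\one_U$ and $|v|\le\one_V$, say with $|V|\le|U|$. For $i,j\ge0$, consider the tiles with $\inf_{I_s}\M\one_U\simeq2^{-i}$ and $\inf_{I_s}\M\one_V\simeq2^{-j}$. Their intervals cover a set of measure $O(2^j|V|)$. By Remark \ref{remloc}, (S2) holds for $f$ on these tiles with $\|f\|_2$ replaced by $E=N(2^j|V|)^{1/2}$.

Apply (S2) to the three functions in turn, and then use (S1) and (S3). With $x=\min(2^{-i}|U|^{-1/2},2^{-j}|V|^{-1/2})$, these tiles contribute at most a constant times
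\[
|U|^{\frac12}|V|^{\frac12}\sum_{n\in\mathbb Z}\min(1,2^{-n}E)\min(1,2^nx)\lesssim|U|^{\frac12}|V|^{\frac12}\eps^{-1}(Ex)^\eps .
\]
Bounding $x$ by the geometric mean with weights $\frac13,\frac23$ gives $Ex\le N2^{-(i+j)/6}(|V|/|U|)^{1/6}$. Summing over $i,j$,
\[
\Lambda_S(f,u,v)\lesssim\eps^{-3}|U|^{\frac12}|V|^{\frac12}(|V|/|U|)^{\eps/6}.
\]
A general $u\in L^2$ is a sum of pieces bounded by $c_n2^{-n/2}\one_{U_n}$, where $|U_n|=2^n$ and $\sum c_n^2\lesssim\|u\|_2^2$. Decompose $v$ likewise. Schur's test costs one more factor $\eps^{-1}$.
\end{proof}

\subsection{Maximal truncations}
In this subsection $I_s\subset J_0$, $|J_0|=1$, and $g,h$ are normalized on $S$. By Remark \ref{remloc} we may assume $\|g\|_2,\|h\|_2\lesssim1$.

\begin{remark}[Deleting tiles]\label{remdel}
Suppose we wish to prove $\Lambda_S^*\le\mathcal C|J_0|$ under hypotheses which pass to subcollections. The best constant $\mathcal C$ for subcollections of the finite set $S$ is finite. The tiles with $I_s$ contained in a set $E$ contribute at most $\mathcal C|E|$. We may therefore delete such tiles, for several sets $E$ of total measure at most $\frac12$, and absorb their contribution.
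\end{remark}

Fix $D\ge10$. Each dyadic $I$ has $DI\subset Q_I$, where $Q_I$ belongs to one of three shifted dyadic grids and $3D|I|\le|Q_I|<6D|I|$. Splitting $S$ in three, we assume that all the intervals $Q_s:=Q_{I_s}$ lie in one grid. The letter $Q$ always denotes an interval of that grid.

A \emph{level function} is a map $Q\mapsto\lambda(Q)\in\{0,1,\dots\}$ with $\lambda(Q')\ge\lambda(Q)$ for $Q'\subset Q$. It splits $S$ into layers $S^l=\{s:\lambda(Q_s)=l\}$. Each maximal interval $Q$ of $\{Q_s:s\in S^l\}$ defines a \emph{block} $S_Q=\{s\in S^l:Q_s\subset Q\}$. A block is \emph{long} if it contains tiles of more than one scale.

\begin{lemma}\label{RM}
Suppose $|a_s|\lesssim1$ and $\lambda(Q_s)\le n$ on $S$, where $n\ge2$. Then
\[
\Lambda_S^*\lesssim\|S\|_f\log n+nD^{-300}+\int\sup_{S_Q\ \mathrm{long}}\one_Q\,T^*_{S_Q}g\,|h| .
\]
\end{lemma}

\begin{proof}
Let $T_I$ be the sum over the tiles with $I_s=I$. For a block $S_Q$, let $\mathcal E_Q(x)$ be the sum of $|T_Ig(x)|$ over those $I$ with $|Q_I|\le|Q|$ for which exactly one of $Q_I\subset Q$, $x\in Q$ holds. These $I$ satisfy $\dist(I,\partial Q)\gtrsim D|I|$. Orthogonality at a single scale gives $\|\chi_I^{-402}T_Ig\|_2\lesssim|I|^{1/2}$. Hence
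\[
\int\mathcal E_Q|h|\lesssim\sum_{|Q_I|\le|Q|}|I|\Big(\frac{\dist(I,\partial Q)}{|I|}\Big)^{-400}\lesssim D^{-399}|Q|,
\]
and $\sum_Q|Q|\lesssim nD$.

Fix $x$ and consider the sum over the tiles with $|Q_s|\ge\ell$. Blocks with $x\notin Q$ contribute at most $\mathcal E_Q(x)$. The others have nested intervals $Q^1\supset Q^2\supset\cdots$. Let $Q^j$ be the last one of length at least $\ell$, if there is one. For $i<j$, the tiles of $S_{Q^i}$ omitted by the truncation lie outside $Q^{i+1}$ and are accounted for by $\mathcal E_{Q^{i+1}}(x)$. Thus
\[
T_S^*g\lesssim\max_{l}\Big|\sum_{l'<l}T_{S^{l'}}g\Big|+\sup_Q\one_QT^*_{S_Q}g+\sum_Q\mathcal E_Q .
\]
By \eqref{signs} and the Rademacher-Menshov dyadic decomposition of $[0,n]$, the first term has $L^2$ norm $O(\|S\|_f\log n)$. Blocks with one scale have $T^*_{S_Q}g=|T_{S_Q}g|$ and are also handled by \eqref{signs}.
\end{proof}

\begin{remark}\label{remweights}
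Given weights $w_I\ge0$ and $\eta>0$, put
\[
W(Q)=\sum_{I:Q_I\supset Q}w_I,\qquad\lambda(Q)=\lfloor W(Q)/\eta\rfloor+\lfloor W(\widehat Q)/\eta\rfloor,
\]
where $\widehat Q$ is the parent of $Q$. On a long block, both integer parts are constant and equal to each other. Therefore $\sum w_I\one_I\le\eta$, the sum being over the intervals of that block. The intervals with $W(Q)>\Theta$ cover a set of measure $O(D\Theta^{-1}\sum|I|w_I)$, and $\lambda\le2\Theta/\eta$ on all the others.
\end{remark}

\begin{lemma}\label{crude}
Under the assumptions of Lemma \ref{basic}, $\Lambda_S^*\lesssim\sigma(\log N)^5$.
\end{lemma}

\begin{proof}
We may take $N$ large. By (S2) and Remark \ref{remloc}, $S$ splits into collections of size at most $2^{-j}\sigma$, $j\ge0$, each a union of trees with $\sum|I_\T|\lesssim(2^jN)^2$. It suffices to treat $j=0$, $\sigma=1$, deleting a set of measure $O(1/N)$. The same argument with $2^jN$ in place of $N$ then gives summable bounds.

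We may assume that each tree is lacunary for two values of $k$. Put $w_s=|a_sb_s|^2$ on the $3$-lacunary trees, and $w_s=|a_sb_s|$ on the others. In both cases $\sum_{s\in\T}|I_s|w_s\lesssim|I_\T|$. Use Remark \ref{remweights} with $w_I=\sum_{I_s=I}w_s$, $D=N$, $\Theta=N^4$ and $\eta=N^{-8}$. By Lemma \ref{basic}, the first two terms in Lemma \ref{RM} are $O((\log N)^5)$.

For a long block $S_Q$ and a $3$-lacunary tree $\T$, the maximal form of the Littlewood-Paley inequality gives
\[
\big\|\chi_{I_\T}^{-2}\,T^*_{\T\cap S_Q}g\big\|_4^4\lesssim\int\Big(\sum_{s\in\T\cap S_Q}w_s\one_{I_s}\Big)^2\le\eta\sum_{s\in\T\cap S_Q}|I_s|w_s .
\]
For the other trees, the triangle and Fefferman-Stein inequalities give the middle expression with power $4$ in place of $2$, and so the same final bound. Sum over $Q$ and use $\|h\chi_{I_\T}^2\|_{4/3}\lesssim|I_\T|^{3/4}$. The last term in Lemma \ref{RM} is then $O(\eta^{1/4}\sum|I_\T|)=O(1)$.
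\end{proof}

\subsection{A Calder\'on-Zygmund decomposition at a given frequency}
Fix a smooth $\vartheta$ supported in $[-1,1]$, with $0\le\vartheta\le1$, $\int\vartheta=1$ and $|\widehat\vartheta(\zeta)|\lesssim\e^{-c\sqrt{|\zeta|}}$. Let $\vartheta_t=t^{-1}\vartheta(\cdot/t)$. Given $S$, $\xi\in\R$ and $0<\eta\le\frac1{10}$, define
\[
d(x)=\min_{s\in S}\big(|I_s|+\dist(x,I_s)\big),\qquad P_\xi f(x)=\int f(y)\e^{i\xi(x-y)}\vartheta_{\eta d(x)}(x-y)\,\d y .
\]
We think of $P_\xi f$ as the good part of $f$ at frequency $\xi$.

\begin{lemma}\label{CZ}
Assume \eqref{favg}. Then $|P_\xi f|\lesssim\min(\|f\|_\infty,\eta^{-1})$, and $[P_\xi f]_{I_s}\lesssim[f]_{I_s}$ for $s\in S$. Furthermore, let $B\ge1$ and let $\T\subset S$ be a $1$-lacunary tree such that $|\xi-\xi_\T|\min(d,|I_\T|)\le B$ on $\supp f$. Then
\[
\sum_{s\in\T}|I_s||\l f-P_\xi f,\varphi_{s,1}\r|^2\lesssim(\eta B)^2|I_\T| .
\]
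\end{lemma}

\begin{proof}
The function $d$ is $1$-Lipschitz and $d\lesssim|I_s|\chi_{I_s}^{-1}$. On the support of $k(x,y)=\vartheta_{\eta d(x)}(x-y)$ we therefore have $d(x)/d(y)=1+O(\eta)$ and $\chi_{I_s}(x)\simeq\chi_{I_s}(y)$. In particular $\int k(x,y)\,\d x=1+O(\eta)$. Since $[x-d(x),x+d(x)]$ contains some $I_s$, the first two claims follow.

Write $\overline{\varphi_{s,1}(x)}=\e^{-i\xi_\T x}\psi_s(x)$, so that $|\psi_s'|\lesssim|I_s|^{-2}\chi_{I_s}^6$. Replacing $\psi_s(x)$ by $\psi_s(y)$ gives $\l P_\xi f,\varphi_{s,1}\r=\l fw,\varphi_{s,1}\r+e_s$, where
\[
w(y)=\int\e^{i(\xi-\xi_\T)(x-y)}k(x,y)\,\d x,\qquad|e_s|\lesssim\frac\eta{|I_s|^2}\int|f|\,d\,\chi_{I_s}^6\lesssim\eta .
\]
On $\supp f$ we have $|w-1|\lesssim\eta+\eta|\xi-\xi_\T|d\lesssim\eta B\chi_{I_\T}^{-1}$. By (S1), $f(1-w)$ has size $O(\eta B)$ on $\T$. For the errors, use $\chi_{I_s}^6\lesssim\chi_{I_\T}^2\chi_{I_s}^2\min(1,|I_s|/d)^2$ and sum first over positions and then over scales. This yields $\sum_{s\in\T}|I_s||e_s|\lesssim\eta\int|f|\chi_{I_\T}^2\lesssim\eta|I_\T|$, which together with $|e_s|\lesssim\eta$ completes the proof.
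\end{proof}

\section{Spans of few frequencies}\label{secspan}

For a list $\G=(\zeta_1,\dots,\zeta_m)$ of reals, let
\[
\Span_j\G=\Big\{\sum n_i\zeta_i:n_i\in\mathbb Z,\ |n_i|\le j\Big\},\qquad\Span\G=\Span_1\G .
\]
In this section $K$ is a large integer and $m\le K$.

\begin{lemma}\label{scales}
The set $\Span_{K^3}\G$ meets at most $K^3$ of the intervals $[2^k,2^{k+1})$, $k\in\mathbb Z$.
\end{lemma}

\begin{proof}
By Cramer's rule, any $m+1$ elements satisfy a nontrivial integer relation with coefficients at most $K^{4K}$. Hence there are no $m+1$ positive elements with successive ratios above $K^{5K}$. The number of intervals is thus $O(K^2\log K)$.
\end{proof}

\begin{lemma}\label{perturb}
Let $0<\alpha\le\alpha'$, and suppose $\Span_{K^3}\G$ does not meet $[2^{-K^2}\alpha,2^{K^2}\alpha']$. Then, by moving each entry of $\G$ by at most $\alpha/K$, we obtain a list $\G'$ such that $\Span_{K^2}\G'$ is $2^{K^2-1}\alpha'$-separated.
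\end{lemma}

\begin{proof}
View $\G$ as a vector in $\R^m$. Let $Z$ be the subspace spanned by the integer vectors $n$ with $\|n\|_\infty\le K^3$ and $|n\cdot\G|<2^{-K^2}\alpha$, and let $\G'$ be the projection of $\G$ onto $Z^\perp$. A basis of $Z$ made of such vectors has Gram determinant at least $1$ and singular values at most $K^4$. Its least singular value is therefore at least $K^{-4K}$. It follows that $|\G-\G'|\le K^{4K+1}2^{-K^2}\alpha\le K^{-5}\alpha$. So for $\|n\|_\infty\le K^3$, either $n\cdot\G'=0$ or $|n\cdot\G'|\ge2^{K^2-1}\alpha'$.
\end{proof}

The next lemma is an analogue of the sampling principle of Magyar, Stein and Wainger \cite{MSW}. It takes the place of Bourgain's multi-frequency lemma \cite{B89}. We write $\Mean$ for the mean value of an almost periodic function.

\begin{lemma}\label{sampling}
Suppose $\Span_{K^2}\G$ is $\delta$-separated. For $\xi\in\Span\G$, let $u_\xi$ be a Schwartz function with spectrum in $[-\delta,\delta]$ and values in a finite dimensional normed space. Then, for $1\le r<\infty$ and with an absolute constant,
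\[
\Big\|\sum_\xi u_\xi(x)\e^{i\xi x}\Big\|_{L^r(\d x)}\lesssim\Big(\Mean_\theta\Big\|\sum_\xi u_\xi(x)\e^{i\xi\theta}\Big\|_{L^r(\d x)}^r\Big)^{\frac1r}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_j=\Span_j\G$. As $\#\Gamma_j\le(2j+1)^K$, there is $j<K^2$ with $\#\Gamma_{j+1}\le2\#\Gamma_j$. The function
\[
V(\theta)=\frac1{\#\Gamma_j}\sum_{\zeta\in\Gamma_{j+1}}\e^{i\zeta\theta}\sum_{\zeta\in\Gamma_j}\e^{-i\zeta\theta}
\]
has Fourier coefficient $1$ at every point of $\Span\G$. By Cauchy-Schwarz and the separation, $|V|$ has bounded averages over all intervals of length $1/\delta$. Take a Schwartz function $\psi$ with $\widehat\psi=1$ on $[-1,1]$. Then
\[
\sum_\xi u_\xi(x)\e^{i\xi x}=\Mean_\theta\int V(x-\theta)\,\delta\psi(\delta(x-y))\sum_\xi u_\xi(y)\e^{i\xi\theta}\,\d y .
\]
The modulus of the kernel has bounded integral in $x$, and bounded integral and mean in $(y,\theta)$. Schur's test gives the claim.
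\end{proof}

\section{Proof of Proposition \ref{local}}\label{secproof}

We may assume that $|J_0|=1$, $f\ge0$, $\|g\|_2,\|h\|_2\lesssim1$, and that $H$ is large. Set
\[
D=\lceil\log H\rceil^5,\qquad K=D^{15},\qquad A=K^3,\qquad L=\log D .
\]
The goal is $\Lambda_S^*\lesssim L^8$. The part of $f$ outside $DJ_0$ has size $O(1/D)$ by (S1), and contributes $O(1)$ by Lemma \ref{crude}. So we assume $\supp f\subset DJ_0$, whence $\|f\|_1\lesssim D$. The intervals $Q_s$ are defined with this $D$ and lie in one grid. Let $\mathcal Q$ consist of these intervals and their ancestors.

\subsection{Reduction to resonant tiles}
Call $\xi$ \emph{large} on $Q\in\mathcal Q$ if
\[
\Big|\int f(y)\e^{-i\xi y}\vartheta_t(x-y)\,\d y\Big|>\frac1D\quad\text{for some }x\in3Q,\ t\in[D^{-3}|Q|,|Q|].
\]

\begin{lemma}[Selection of frequencies]\label{select}
There are finite lists $\G(Q)$, $Q\in\mathcal Q$, with the following properties.
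\begin{itemize}
\item[(i)] If $Q'\subset Q$, then $\G(Q)$ is an initial segment of $\G(Q')$.
\item[(ii)] The intervals with $\#\G(Q)\ge K$ cover a set of measure $O(1/D)$.
\item[(iii)] If $\#\G(Q)<K$ and $\xi$ is large on $Q$, then $\dist(\xi,\Span\G(Q))\le A/|Q|$.
\end{itemize}
\end{lemma}

The proof is in Section \ref{secsel}. By Remark \ref{remdel}, we may assume $\#\G(Q_s)<K$ for all $s\in S$. Call $s$ \emph{resonant} if
\[
\dist(\xi_s,\Span\G(Q_s))\le2A/|Q_s|.
\]

Let $\T$ be a $1$-lacunary tree of nonresonant tiles. Since $|\xi_s-\xi_\T|\le A/|Q_s|$, properties (i) and (iii) show that $\xi_\T$ is not large on any $Q\supset Q_s$ with $s\in\T$. Apply Lemma \ref{CZ} with $\T$ in place of $S$, $\xi=\xi_\T$, $\eta=1/D$ and $B=1$. Given $x$, take $s\in\T$ attaining $d(x)$, and let $Q\supset Q_s$ be minimal with $|Q|\ge d(x)$. Then $x\in3Q$ and $|Q|\le6Dd(x)$, so $|P_\xi f(x)|\le1/D$.

By (S1) and Lemma \ref{CZ}, $f$ thus has size $O(1/D)$ on the nonresonant tiles. By Lemma \ref{crude} they contribute $O(1)$. From now on, all tiles of $S$ are resonant.

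\begin{lemma}[$L^2$ estimate]\label{L2}
After deleting the tiles whose intervals lie in a certain set of measure $O(1/D)$, we have $\|S\|_f\lesssim L^7$.
\end{lemma}

The proof is in Section \ref{secL2}. We perform this deletion.

\subsection{Main argument}
Consider the intervals $Q\in\mathcal Q$ with $\#\G(Q)<K$. Let $\mathcal K(Q)$ be the set of numbers $2^k$ such that $\Span_{K^3}\G(Q)$ meets $[2^{k-K^2},2^{k+K^2}]$. By Lemma \ref{scales}, $\#\mathcal K(Q)\le3K^5$. Therefore
\[
\lambda(Q)=7K^5\#\G(Q)+\#\{t\in\mathcal K(Q):t\le|Q|^{-1}\}+\#\{t\in\mathcal K(Q):t<|Q|^{-1}\}
\]
is a level function, bounded by $K^7$.

Let $S_Q$ be a long block. The list $\G(Q_s)=\G(Q)$ is constant on it, and $\mathcal K(Q)$ does not meet $[\alpha,\alpha']$, where $\alpha=|Q|^{-1}$ and $\alpha'=\max_{s\in S_Q}|Q_s|^{-1}$. Let $\G'$ be given by Lemma \ref{perturb}. Each $s\in S_Q$ then has a \emph{center} $\xi(s)\in\Span\G'$ with $|\xi_s-\xi(s)|\le3A/|Q_s|$. The interval $\omega_{s,k}$ lies within $O(A\alpha')$ of $\gamma_k\xi(s)$, and $A\alpha'$ is much smaller than the separation $2^{K^2-1}\alpha'$. Consequently, wave packets with different centers have disjoint spectra, and Lemma \ref{sampling}, with the list $\gamma_k\G'$, applies to their sums.

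Let $S''$ consist of the tiles of long blocks with $\gamma_3\xi(s)\in2\omega_{s,3}$, and let $S'=S\setminus S''$.

\subsubsection{The collection $S'$}
We apply Lemma \ref{RM} with the level function $\lambda$. Its first two terms are $O(L^8)$. Each long block of $S'$ lies in a long block of $S$. For its tiles, $|I_s|\dist(\gamma_3\xi(s),\omega_{s,3})$ lies between $c$ and $CA$. Split these tiles into $O(L)$ classes, so that in each class this quantity is constant up to a factor $2$ and distinct scales differ by a large constant factor.

Let $Y$ be the intersection of a class with a long block, and write $T_Yg=\sum_\xi u_\xi(x)\e^{i\gamma_3\xi x}$ according to the centers. Truncating at scale $\ell$ amounts to applying one and the same smooth low-pass filter to all the $u_\xi$. Apply Lemma \ref{sampling} with values in $\ell^\infty$, indexed by the truncations. This gives
\[
\|T_Y^*g\|_2^2\lesssim\Mean_\theta\Big\|\M\Big(\sum_\xi u_\xi\e^{i\gamma_3\xi\theta}\Big)\Big\|_2^2\lesssim\sum_\xi\|u_\xi\|_2^2=\|T_Yg\|_2^2 .
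\]
Sum over the blocks by \eqref{signs}, and over the classes by the triangle inequality. The last term in Lemma \ref{RM} is $O(L\|S\|_f)$, so $\Lambda^*_{S'}\lesssim L^8$.

\subsubsection{The collection $S''$}
Let $w_I=(\sum_{s\in S'',I_s=I}|a_sb_s|^2)^{1/2}$. We claim that
\begin{equation}\label{ell1}
\sum_I|I|w_I\lesssim K^8 .
\end{equation}
Fix a long block $S_Q$ of $S$ and put $Y=S''\cap S_Q$. For $s\in Y$ we have $|\xi_s-\xi(s)|\lesssim|I_s|^{-1}$. By \eqref{rankone}, $\e^{-i\gamma_k\xi(s)x}\varphi_{s,k}$ is a bump on $I_s$ with mean zero for $k=1,2$. The Littlewood-Paley inequality around each center, together with Remark \ref{remloc}, gives
\begin{equation}\label{gsum}
\sum_{s\in Y}|I_s||b_s|^2\lesssim\|g\chi_Q^2\|_2^2\lesssim|Q| .
\end{equation}

For each interval $I$ of $Y$, choose $s(I)\in Y$ with that interval maximizing $|a_s|$. Let $\Gamma$ be the maximum of $|V|^{-1}\sum_{I\subset V}|I||a_{s(I)}|^2$ over dyadic $V$. It is attained at an interval $V$ of $Y$. Put
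\[
F=\chi_V^{-2}\sum_{I\subset V}|I|a_{s(I)}\varphi_{s(I),1},\qquad q=\log H.
\]
Apply Lemma \ref{sampling} to $F$ with $r=q$. For each $\theta$, the function on the right side is a sum of mean zero bumps with coefficients of modulus $|a_{s(I)}|$. It has BMO norm $O(\Gamma^{1/2})$ and $L^2$ norm $O(\Gamma^{1/2}|V|^{1/2})$. The John-Nirenberg inequality yields $\|F\|_q\lesssim q\,\Gamma^{1/2}|V|^{1/q}$. Also $\|f\chi_V^2\|_{q'}\lesssim H^{1/q}|V|^{1/q'}$, by \eqref{favg}. Hence
\[
\Gamma|V|=\l f\chi_V^2,F\r\lesssim q\,\Gamma^{1/2}|V|,
\]
that is, $\Gamma\lesssim q^2$. By \eqref{gsum} and Cauchy-Schwarz, the block contributes $O(q|Q|)$ to \eqref{ell1}. Since $\sum|Q|\lesssim K^7D$, the claim follows.

Now apply Lemma \ref{RM} to $S''$, with the level function of Remark \ref{remweights} for $\Theta=K^9$ and $\eta=K^{-10}$. This requires deleting a set of measure $O(D/K)$, and gives $n=2K^{19}=2D^{285}$. The first two terms are again $O(L^8)$. Linearize the supremum in the last term by disjoint sets $E_Q\subset Q$. Since $\|\chi_I^{-2}T_Ig\|_2\lesssim w_I|I|^{1/2}$, that term is bounded by a constant times
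\begin{align*}
\sum_Q\sum_{I\text{ in }S''_Q}w_I|I|\inf_I\M_2(h\one_{E_Q})&\le\eta\sum_Q\int_Q\M_2(h\one_{E_Q})\\
&\lesssim\eta\sum_Q|Q|^{\frac12}\|h\one_{E_Q}\|_2\lesssim\eta(nD)^{\frac12}\lesssim1 .
\end{align*}
Thus $\Lambda_{S''}^*\lesssim L^8$. This proves Proposition \ref{local}, given Lemmata \ref{select} and \ref{L2}.

\section{Proof of the $L^2$ estimate, Lemma \ref{L2}}\label{secL2}

\subsection{Sorting the tiles}
Let $m_+(s)=\#\G(Q_s)$. Let $m_-(s)$ be the least $m$ such that $\xi_s$ lies within $2A/|Q_s|$ of the span of the first $m$ entries of $\G(Q_s)$. Write $\nu(m)$ for the $2$-adic valuation of $m+1$. Between two integers with the same $\nu$ lies one with a larger $\nu$. Hence $\nu$ has a unique maximum point $m(s)$ on $[m_-(s),m_+(s)]$. Let $S_m=\{s:m(s)=m\}$.

The \emph{$m$-tops} are the maximal intervals of $\{Q_s:m_+(s)\ge m\}$. They are disjoint, have total length $O(D)$, and will stay fixed when tiles are deleted. For an $m$-top $Q$, let $S_{m,Q}=\{s\in S_m:Q_s\subset Q\}$, and let $\Xi_{m,Q}$ be the span of the first $m$ entries of $\G(Q)$. Then
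\begin{equation}\label{near}
\dist(\xi_s,\Xi_{m,Q})\le2A/|Q_s|\qquad\forall s\in S_{m,Q}.
\end{equation}
We will show that, after deletions,
\begin{align}
&\|S_m\|_f\lesssim L^6,\label{diag}\\
&\|(T_{S_m})^\dagger T_{S_{m'}}\|+\|T_{S_m}(T_{S_{m'}})^\dagger\|\lesssim K^{-2}\quad\text{if }m<m',\ \nu(m)=\nu(m').\label{offdiag}
\end{align}
Here $\dagger$ is the $L^2$ adjoint, and the $a_s$ may be multiplied by arbitrary unimodular constants. There are at most $K$ values of $m$ and $O(L)$ values of $\nu$, so Lemma \ref{L2} then follows from the Cotlar-Stein lemma.

\subsection{Proof of \eqref{diag}}
\subsubsection{Decomposition of $f$}
Fix an $m$-top $Q$ and let $\Xi=\Xi_{m,Q}$. Let $d$ be the function of Lemma \ref{CZ} for $S$, and put $\rho=A^3$. By Lemma \ref{scales}, the range of $\rho/d$ on $Q$ is covered by $O(A)$ disjoint intervals $[\alpha_r,\alpha_r')$ of the following kind: either $\alpha_r'\le2\alpha_r$, or the interval contains no difference of two points of $\Xi$. Let $f^r$ be the restriction of $f$ to $\{y\in Q:\rho/d(y)\in[\alpha_r,\alpha_r')\}$. We claim that
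\begin{equation}\label{band}
Y\subset S_{m,Q},\quad\sup_{s\in Y}[f^r]_{I_s}\lesssim\sigma,\quad A^{-1}\lesssim\sigma\le1\quad\Longrightarrow\quad\|Y\|_{f^r}\lesssim\sigma L^4 .
\end{equation}

If $|Q_s|<2A/\alpha_r'$, then $\chi_{I_s}\lesssim|I_s|/d\lesssim A^{-2}$ on $\supp f^r$. By (S1) and Lemma \ref{basic}, these tiles contribute $O(DA^{-2})$, which is acceptable.

For the other tiles, choose a maximal $\alpha_r'$-separated subset $\Xi_r\subset\Xi$. Each point of $\Xi$ is at distance less than $\alpha_r'$ from $\Xi_r$, and hence at distance at most $2\alpha_r$. By \eqref{near}, the tiles split into sets $Y_\xi$, $\xi\in\Xi_r$, with
\[
|\xi_s-\xi|\le2\alpha_r+2A/|Q_s|\le3\alpha_r'\qquad\forall s\in Y_\xi .
\]
The intervals $\omega_{s,k}$, $s\in Y_\xi$, lie within $O(\alpha_r')$ of $\gamma_k\xi$, and these bands have bounded overlap. By Plancherel and Cauchy-Schwarz, it suffices to bound each $\|Y_\xi\|_{f^r}$.

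Apply Lemma \ref{CZ} to $f^r$ with $\eta=\rho^{-2}$. As $d\le\rho/\alpha_r$ on $\supp f^r$, every tree in $Y_\xi$ satisfies its hypothesis with $B\simeq\rho$. The good part $P_\xi f^r$ is $O(\rho^2)$ and has size $O(\sigma)$. The bad part $f^r-P_\xi f^r$ is $O(H)$ and has size $O(1/\rho)$. Lemma \ref{basic} gives $\|Y_\xi\|_{f^r}\lesssim\sigma L^4+D/\rho$, which proves \eqref{band}.

\subsubsection{Summation of the pieces}
Let $2^{i_*}\simeq A$. For $0\le i<i_*$, let $\mathcal J_{r,i}$ consist of the maximal intervals $J\subset Q$, in the grid of $Q$, on which $f^r$ has average above $2^{-i}$. Let $\mathcal J_{r,i_*}=\{Q\}$. For each $r$ and $s\in S_{m,Q}$, take the least $i$ such that $I_s\subset3J$ for some $J\in\mathcal J_{r,i}$, and assign $s$ to one such $J$.

Then $[f^r]_{I_s}\lesssim2^{-i}$. For $i=0$ this follows from \eqref{favg}. For $i>0$, note that $Q\cap2^nI_s$ is covered by at most two grid intervals $V\subset Q$ with $|V|\le2^n|I_s|$ and $I_s\subset3V$. By minimality of $i$, the average of $f^r$ on each of them is at most $2^{1-i}$.

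By \eqref{band} and Remark \ref{remloc}, the tiles assigned to $J\in\mathcal J_{r,i}$ contribute at most
\begin{equation}\label{piece}
C2^{-i}L^4\|u\chi_J^2\|_2\|v\chi_J^2\|_2
\end{equation}
to $\Lambda_{S_{m,Q}}(f^r,u,v)$. Since $DI_s\subset Q$, the function $f\one_{\R\setminus Q}$ has size $O(1/D)$ on $S_{m,Q}$. By Lemma \ref{basic} it also obeys \eqref{piece}, with $i=0$ and all of $S_{m,Q}$ assigned to $J=Q$.

Let $\mathcal J^{m,i}$ be the family of all intervals that received a tile at level $i$, with multiplicity, as $Q$ and $r$ vary. It satisfies the packing condition $\sum_{J\subset V}|J|\lesssim2^i|V|$. Indeed, for $i<i_*$ we use $\sum_{Q,r}f^r\le f$, together with $\int_Vf\lesssim|V|$ whenever $3V$ contains some $I_s$. For $i=i_*$ we use that there are $O(A)$ values of $r$.

Put $N_{m,i}=\sum_{J\in\mathcal J^{m,i}}\chi_J^2$. By duality and the maximal theorem, $\|N_{m,i}\|_t\lesssim t2^iD^{1/t}$ for $t\ge2$. Taking $t=20L$ shows that
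\[
E=\bigcup_{m,i}\{N_{m,i}>CL2^i\}
\]
has measure $O(1/D)$. Delete the tiles with $I_s\subset E$, and keep in $\mathcal J^{m,i}$ only those intervals which still have an assigned tile. Then
\begin{equation}\label{overlap}
\sum_{J\in\mathcal J^{m,i}}\chi_J^4(y)\lesssim L2^i\qquad\forall y\in\R .
\end{equation}
To see this, consider the intervals with $\chi_J(y)\ge2^{-n}$. The triple of the shortest one contains a point $z\notin E$, and $\chi_J(z)\gtrsim2^{-n}$ for all of them. There are thus $O(4^nL2^i)$ such intervals, and \eqref{overlap} follows by summing over $n$.

Summing \eqref{piece} by Cauchy-Schwarz and \eqref{overlap}, and then over the $O(L)$ values of $i$, gives \eqref{diag}.

\subsection{Proof of \eqref{offdiag}}
For every top $Q$, delete the tiles with $I_s$ contained in the $K^{-2}|Q|$-neighborhood of $\partial Q$. These neighborhoods have total measure $O(D/K)$.

Let $Q$ be a top. Suppose that the tiles of $Y$ have $Q_s\subset Q$, and that those of $Y'$ have $Q_s\cap Q=\emptyset$ and $|Q_s|\le|Q|$. We claim that
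\begin{equation}\label{inout}
|\l T_Yu,T_{Y'}v\r|\lesssim K^{-3}\|u\chi_Q^2\|_2\|v\chi_Q^2\|_2 .
\end{equation}
Fix a dyadic length $\ell\simeq K^{-3}|Q|$, and group the tiles according to the smallest dyadic interval $J\supset I_s$ with $|J|\ge\ell$. In all cases $\dist(J,\partial Q)\gtrsim D|J|$, either because $J=I_s$ and $DI_s\subset Q_s$, or by the last deletion. For groups $Y_J\subset Y$ and $Y'_{J'}\subset Y'$, we therefore have $\sup\chi_J\chi_{J'}\lesssim D^{-1}\chi_Q(c(J'))$.

By Lemma \ref{basic} and Remark \ref{remloc}, $\|\chi_J^{-200}T_{Y_J}u\|_2\lesssim D\|u\chi_J^2\|_2$, and likewise for $J'$. Also $\chi_J\lesssim\chi_Q$ and $\chi_{J'}\lesssim\chi_Q/\chi_Q(c(J'))$. Hence the pair $(J,J')$ contributes at most
\[
CD^{-198}\chi_Q(c(J'))^{198}\|u\chi_Q^2\|_2\|v\chi_Q^2\|_2 .
\]
Summing over $J,J'$ costs $O(K^6)$, and $K^6D^{-198}\le K^{-3}$. This proves \eqref{inout}.

Now let $m<m'$ with $\nu(m)=\nu(m')$. Take $s\in S_{m,Q}$ and $s'\in S_{m',Q'}$. Either $Q\cap Q'=\emptyset$ or $Q'\subset Q$. Suppose the latter. We make two observations.

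First, $Q_s\not\subset Q'$. Otherwise $[m_-(s),m_+(s)]$ would contain both $m$ and $m'$, contrary to the uniqueness of $m(s)$.

Second, if $|Q_s|>|Q'|$, then $\omega_{s,k}\cap\omega_{s',k}=\emptyset$ for each $k$. Otherwise $|\xi_s-\xi_{s'}|\le A/|Q_{s'}|$. Since $|Q_s|\ge2|Q_{s'}|$, \eqref{near} would give $m_-(s')\le m$, contrary to the uniqueness of $m(s')$.

Consequently, the pairs $(s,s')$ that contribute to $\l T_{S_m}u,T_{S_{m'}}v\r$ fall into the following disjoint product sets.
\begin{itemize}
\item For each $m$-top $Q$: the tiles $s\in S_{m,Q}$, paired with those $s'$ whose top is disjoint from $Q$ and shorter than $Q$.
\item For each $m'$-top $Q'$: the tiles $s'\in S_{m',Q'}$, paired with those $s$ with $|Q_s|\le|Q'|$ whose top either contains $Q'$, or is disjoint from $Q'$ and not longer than $Q'$.
\end{itemize}
Estimate \eqref{inout} applies to each of these. The tops that carry tiles belong to $\mathcal J^{m,0}$ or $\mathcal J^{m',0}$, so by \eqref{overlap} the total is $O(LK^{-3}\|u\|_2\|v\|_2)$. Exchanging the second and third wave packets gives the same bound for the adjoints. This proves \eqref{offdiag}. \qed

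\section{Proof of the selection Lemma \ref{select}}\label{secsel}

\subsection{Construction of the lists}
Since $\|f\|_1\lesssim D$, only intervals with $|Q|\lesssim D^5$ can have large frequencies. There are finitely many of these in $\mathcal Q$, and their dilates $5Q$, together with $\supp f$, lie in an interval $U$ of length $O(D^5)$.

We go through them in order of nonincreasing length and select pairs $(Q_i,\zeta_i)$, $i=1,2,\dots$. At any moment, $\G(Q)$ is the list, in order of selection, of those $\zeta_i$ with $|Q_i|\ge|Q|$ and $Q\subset11Q_i$. On reaching $Q$, we keep selecting pairs $(Q,\zeta)$ as long as $\#\G(Q)<K$ and there is a frequency $\zeta$, large on $Q$, with $\dist(\zeta,\Span\G(Q))>A/|Q|$.

The final lists satisfy (iii). They also satisfy (i), because $11Q_i$ is a union of grid intervals of length $|Q_i|$. Since $K=D^{15}$, property (ii) will follow from
\begin{equation}\label{packing}
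\sum_i|Q_i|\lesssim D^{14}.
\end{equation}

\subsection{Proof of \eqref{packing}}
Let $x_i,t_i$ witness that $\zeta_i$ is large on $Q_i$. For a suitable $\theta_i$, the function
\[
X_i(y)=\vartheta\Big(\frac{x_i-y}{t_i}\Big)\cos(\zeta_iy+\theta_i)
\]
is supported in $5Q_i$ and satisfies $\int fX_i>t_i/D$. By \eqref{favg}, $\int fX_i^2\lesssim|Q_i|\le D^3t_i$.

Put $\Sigma=\sum t_i$, and consider the Riesz product $R=\prod_i(1+D^{-5}X_i)$. We use $z\le\log(1+z)+z^2$ for $|z|\le\frac12$, and $\log R\le\log H+R/H$. As $0\le f\le H$, these give
\begin{equation}\label{riesz}
D^{-6}\Sigma\le\int f\log R+CD^{-7}\Sigma\le\|f\|_1\log H+\int_UR+CD^{-7}\Sigma .
\end{equation}

Expand $R$, and consider a nonzero product $\prod_{j\in P}X_j$ whose largest index is $i$. For $j\in P\setminus\{i\}$, the intervals $5Q_j$ and $5Q_i$ meet, so $Q_i\subset11Q_j$. Thus $\zeta_j$ belonged to $\G(Q_i)$ when $\zeta_i$ was selected. In particular, there are at most $2^K$ such sets $P$ for each $i$. Moreover, the product of the cosines is an average of exponentials with frequencies $|\zeta|>A/|Q_i|$.

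The Fourier transform of the product of the windows is a convolution. Estimate its $i$-th factor in $L^\infty$ and the others in $L^1$, using the decay of $\widehat\vartheta$, the subadditivity of the square root, and $t_j\ge D^{-3}|Q_i|$. We obtain
\[
\Big|\int\prod_{j\in P}X_j\Big|\le C^Kt_i\exp\big(-c\sqrt{A/D^3}\big)=C^Kt_i\exp(-cKD^6).
\]
Hence $\int_UR\le|U|+D^{-7}\Sigma$. Since $D$ is large, \eqref{riesz} gives $\Sigma\lesssim D^{11}$. As $|Q_i|\le D^3t_i$, this is \eqref{packing}. \qed

\end{document}
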